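\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbf E}
\newcommand\cS{\mathcal S}
\newcommand\cQ{\mathcal Q}
\newcommand\osc{\operatorname{osc}}
\newcommand\Bdd{\mbox{\textsc{Bdd}$(\Lambda)$}}
\newcommand\fl[1]{\lfloor #1\rfloor}
\newcommand\step[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Typical correlations of the McCoy--Wu model]{Typical correlations of the McCoy--Wu Ising model via s-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of the logarithms of spin correlations in the planar Ising model with random layered couplings, and in the ground state of the random transverse-field Ising chain. At criticality, $-n^{-1/2}\log\langle\sigma_{nx}\sigma_{ny}\rangle$ converges to an explicit random pseudometric built from a Brownian path. This proves a prediction of D.~S.~Fisher and identifies the limit. We also prove activated scaling along the layers, and compute the typical and the averaged correlation lengths, whose exponents are $1$ and $2$. The disorder may have any fixed strength. The geometric input is a variant of the cutting and welding of s-embeddings introduced in \cite{Mah23}.
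\end{abstract}

\maketitle

\section{Introduction, main results and perspectives}

\subsection{General context}
A \emph{layered} Ising model on $\Z^2$ is given by two sequences $(K_k)_{k\in\Z}$ and $(L_k)_{k\in\Z}$ of positive numbers. A configuration $\sigma\in\{\pm1\}^{\Z^2}$ has the formal weight
\[
\exp\sum_{k,t}\big(K_k\,\sigma_{k,t}\sigma_{k+1,t}+L_k\,\sigma_{k,t}\sigma_{k,t+1}\big).
\]
McCoy and Wu \cite{MW} took the couplings independent from one column to the next, and obtained one of the first solvable disordered models. The exact analysis gives access to the free energy and to boundary spins \cite{MW,McC}. Correlations of bulk spins are much harder, as they are determinants of growing size with no Toeplitz structure.

What is expected of them comes from Shankar and Murthy \cite{SM} and from Fisher \cite{F92,F95}. Fisher applied the strong-disorder renormalization of \cite{MDH} to the quantum version of the model and predicted the following.
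\begin{itemize}
\item At criticality, the correlation $C(n)$ of two spins lying $n$ layers apart is stretched exponential and does not self-average: $-n^{-1/2}\log C(n)$ has a non-degenerate universal limit law.
\item Distances $n$ across the layers correspond to distances $e^{c\sqrt n}$ along them. This is called \emph{activated scaling}.
\item Above the critical temperature there are two correlation lengths. The typical one diverges with exponent $1$, and the averaged one with exponent $2$.
\end{itemize}
These statements are a large part of the physical picture of an \emph{infinite-randomness} critical point; see \cite{YR} for numerics and \cite{IM} for a survey. In this article we prove them, and we give a formula for the limit.

Our starting point is \cite{Mah23}, where crossing estimates are proved for s-embeddings whose origami map is $\kappa$-Lipschitz, $\kappa<1$, above some scale. The embedding of the McCoy--Wu model violates this hypothesis. However, the proof in \cite{Mah23} shows that one may cut a piece out of an embedding, weld it to a regular lattice and return to the original model by monotonicity. We use this idea to \emph{create} the missing hypothesis, one strip at a time. The scale at which it starts to hold is exponentially large, and its logarithm turns out to govern the correlations.

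\subsection{Definition of the potential and the associated metric}
We say that a layered model satisfies \Bdd\ if all $K_k,L_k$ lie in $[\Lambda^{-1},\Lambda]$. Its \emph{potential} $V:\Z\to\R$ is defined by
\begin{equation}\label{eq:V}
V_0=0,\qquad V_{k+1}-V_k=\xi_k:=2L_k+\log\tanh K_k .
\end{equation}
For an interval $I\subset\Z$, we write $G_I(u,v)=\langle\sigma_u\sigma_v\rangle$ for the model on the strip $I\times\Z$ with free boundary conditions. We write $G=G_\Z$ for the plus state in the plane. For integers $x,y$, the notation $G_I(x,y)$ refers to the vertices $(x,0)$ and $(y,0)$.

\begin{definition}
Let $w:\R\to\R$ be continuous. For $a\le b$, set
\[
R_w(a,b):=\max_{a\le s\le t\le b}(w_t-w_s),\qquad
\ell_w(a,b)=\ell_w(b,a):=R_w(a,b)-(w_b-w_a).
\]
We call $[a,b]$ a \emph{climb}, of height $w_b-w_a$, if $\ell_w(a,b)=0$. For an interval $U$ and $x,y\in U$, define
\begin{equation}\label{eq:d}
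d^U_w(x,y):=\inf\Big\{\sum_{i=1}^{j}\ell_w(x_{i-1},x_i)\ :\ j\ge1,\ x_0=x,\ x_j=y,\ x_i\in U\Big\},
\end{equation}
and $d_w:=d_w^{\R}$.
\end{definition}

In words, a climb is an interval on which $w$ is minimal at the left end and maximal at the right end, and $d_w$ is the largest pseudometric below $\ell_w$. The chains in \eqref{eq:d} need not be monotone. One has $0\le\ell_w(a,b)\le2\osc_{[a,b]}w$, so $d_w$ is continuous. We use the notation $R_V,\ell_V$ on integer intervals as well.

\subsection{Main results}
Let $(J_k,J'_k)_{k\in\Z}$ be i.i.d.\ pairs with values in a compact subset of $(0,\infty)^2$, and denote by $\E$ the expectation over them. The McCoy--Wu model at inverse temperature $\beta$ has $K_k=\beta J_k$ and $L_k=\beta J'_k$. The function $m(\beta):=\E[\xi_0]$ is smooth, has a positive derivative, and vanishes at a unique point $\beta_c$. This is the critical point of \cite{MW}. We assume that the variance $\varsigma^2$ of $\xi_0$ at $\beta_c$ is positive. Below, $\mathsf B$ is a standard two-sided Brownian motion.

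\begin{theorem}\label{thm:main}
Let $\alpha\in\R$, $\beta=\beta_c+\alpha n^{-1/2}$ and $W_x:=\varsigma\mathsf B_x+\alpha m'(\beta_c)x$. Then
\[
\Big(-\frac1{\sqrt n}\log G(\fl{nx},\fl{ny})\Big)_{x,y\in\R}\ \longrightarrow\ \big(d_W(x,y)\big)_{x,y\in\R}
\]
in law, for the locally uniform topology. The variable $d_W(0,1)$ is almost surely positive and is not constant. In particular, at $\beta_c$,
\[
-\frac{\log G(0,n)}{\varsigma\sqrt n}\ \longrightarrow\ d_{\mathsf B}(0,1)\quad\text{in law}.
\]
\end{theorem}

The next theorem treats spins in different rows. For $\gamma>0$, let
\[
d_w^{[\gamma]}(x,y):=\inf\big\{d_w(x,a)+d_w(a,y)\ :\ [a,b]\text{ is a climb of height at least }\gamma\big\}.
\]

\begin{theorem}\label{thm:time}
Let $\beta=\beta_c$, $W=\varsigma\mathsf B$, $x,y\in\R$, and let $t_n$ be integers such that $n^{-1/2}\log t_n\to\gamma\in(0,\infty)$. Then
\[
-\frac1{\sqrt n}\log G\big((\fl{nx},0),(\fl{ny},t_n)\big)\ \longrightarrow\ d_W^{[\gamma]}(x,y)\quad\text{in law}.
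\]
\end{theorem}

\begin{theorem}\label{thm:lengths}
Let $\beta<\beta_c$ and $p>0$. Then
\[
\frac1n\log G(0,n)\to m(\beta)\ \ \text{a.s.},\qquad
\frac1n\log\E\big[G(0,n)^p\big]\to\log\min_{0\le s\le p}\E\big[e^{s\xi_0}\big].
\]
Hence, as $\beta\uparrow\beta_c$, the inverse typical and the inverse averaged correlation lengths are respectively equivalent to
\[
m'(\beta_c)(\beta_c-\beta)\qquad\text{and}\qquad \frac{m'(\beta_c)^2}{2\varsigma^2}(\beta_c-\beta)^2 .
\]
\end{theorem}

These results come from the following statement, which involves no randomness.

\begin{theorem}\label{thm:det}
Consider a sequence of layered models satisfying \Bdd\ for a fixed $\Lambda$, with potentials $V^n$. Assume that $\lambda_n/\log n\to\infty$ and that $\lambda_n^{-1}V^n_{\fl{nx}}$ converges locally uniformly to a continuous function $w_x$.
\begin{enumerate}
\item[(i)] For $U=[A,B]$ and $U_n=[\fl{nA},\fl{nB}]$, one has, uniformly on $U^2$,
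\[
-\lambda_n^{-1}\log G_{U_n}(\fl{nx},\fl{ny})\to d^U_w(x,y).
\]
\item[(ii)] Assume either \textup{(a)} that each compact set is contained in a climb of $w$, or \textup{(b)} that $w_x/x\to-\mu<0$ as $|x|\to\infty$. Then, locally uniformly,
\[
-\lambda_n^{-1}\log G(\fl{nx},\fl{ny})\to d_w(x,y).
\]
\end{enumerate}
\end{theorem}

Let us list some further consequences.
\begin{itemize}
\item Theorems \ref{thm:main}, \ref{thm:lengths} and \ref{thm:det} hold for the ground state of the transverse-field Ising chain, which is the setting of \cite{F92,F95}. This is proved in Section \ref{sub:quantum}.
\item For $2j$ spins in one row, the limit is the minimal $d_w$-length of a perfect matching of their positions. Indeed, the correlation is at least each product of two-point functions along a matching, by Griffiths' inequality. It is at most the sum of these products, by \cite{New}.
\item Theorem \ref{thm:det} applies to dependent or aperiodic couplings as soon as the potential has a continuous scaling limit.
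\end{itemize}

The proof has two parts. The welding argument bounds the vertical correlation length of a strip $[a,b]\times\Z$ by $e^{R_V(a,b)}$, up to a power of its width. Combined with an exact fermionic identity, this gives an upper and a lower inequality for every subsequential limit of the rescaled logarithms. We then show that $d_w$ is the only pseudometric satisfying both.

\subsection{Novelties of the paper, related works and open questions}
To our knowledge, the existence of the limit in Theorem \ref{thm:main} had not been proved before, and the formula \eqref{eq:d} is new also at the heuristic level. The closest physical work besides \cite{F92,F95} is that of Fisher and Young \cite{FY}, who treat the two \emph{end} spins of a finite chain by renormalization. The typical correlation length in Theorem \ref{thm:lengths} agrees with the one in \cite{SM}. The order in which we eliminate climbs in Section \ref{sec:proof} is Fisher's decimation rule. We use it only as an induction on a limiting object, so that no renormalized Hamiltonian has to be controlled.

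On the mathematical side, Chelkak, Hongler and Mahfouf \cite{CHM} express the magnetization of a zig-zag layered model through Hankel determinants, construct the s-embedding of that model, and raise the question of the asymptotics for random couplings. Section \ref{sub:layered} adapts their embedding to straight layers. The free energy is studied in \cite{CGG}. Strong-disorder renormalization has been justified for Sinai's diffusion \cite{Chl} and for the classical random-field Ising chain \cite{CGH}, using the Brownian extrema of \cite{NP}. The s-embedding technique has reached periodic graphs \cite{Che20}, strong crossing estimates \cite{CW} and disorder that vanishes with the mesh \cite{Mah25}. In those settings correlations decay polynomially.

We do not obtain a closed form for the density of $d_{\mathsf B}(0,1)$. Polynomial factors are invisible at our precision, so Fisher's predictions for \emph{averaged} correlations at $\beta_c$ are not addressed here.

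\section{Definitions and reminders on layered s-embeddings}

From now on $C,c>0$ denote constants that depend only on $\Lambda$, unless stated otherwise. For a finite interval $I=[a,b]\subset\Z$ we set
\[
N:=b-a+1,\qquad \tau_I:=N^3e^{R_V(a,b)},\qquad \chi_I(x,y):=\sum_{t\in\Z}G_I((x,0),(y,t)).
\]
The sum converges by the Perron--Frobenius theorem. Note that \Bdd\ gives $|\xi_k|\le C$.

\subsection{Correlation inequalities}\label{sub:ineq}
Let $I$ be a finite interval or $\Z$. We use three classical facts.
\begin{enumerate}
\item[(A)] (Griffiths.) Correlations increase with the couplings and with $I$, and $G_I(u,v)\ge G_I(u,z)G_I(z,v)$. Thus $-\log G_I$ is a pseudometric.
\item[(B)] (Messager--Miracle-Sol\'e \cite{MMS}.) The function $G_I((x,0),(y,t))$ is non-increasing in $|t|$. This only needs the invariance under reflections in horizontal lines.
\item[(C)] (Simon--Lieb \cite{Lieb}.) If $S=[p,q]\subset I$, $u\in S\times\Z$ and $v\in I\times\Z$, then
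\begin{multline*}
G_I(u,v)\le \mathbf 1_{v\in S\times\Z}\,G_S(u,v)+K_{p-1}\sum_tG_S(u,(p,t))\,G_I((p-1,t),v)\\
+K_q\sum_tG_S(u,(q,t))\,G_I((q+1,t),v).
\end{multline*}
A sum is omitted if the column $p-1$, respectively $q+1$, is not in $I$.
\end{enumerate}
To get (C) from \cite{Lieb}, take as inner system the strip $S\times\Z$ with the horizontal edges leaving it. Take as separating set the outer endpoints of these edges, together with $v$ if $v\in S\times\Z$. A pendant edge multiplies a correlation by $\tanh K\le K$. One truncates the strip at height $T$ and lets $T\to\infty$.

\subsection{Crossing estimates on s-embeddings}
A proper s-embedding $\cS$ \cite{Che20} is a tiling of the plane by tangential quadrilaterals, not necessarily convex. Their vertices are alternately spins ($\circ$) and dual vertices ($\bullet$). If $\phi^\circ_{0,1}$ and $\phi^\bullet_{0,1}$ are the half-angles of a tile, the coupling $J$ between its two spins is given by
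\begin{equation}\label{eq:weight}
\sinh^2 2J=\frac{\sin\phi^\circ_0\,\sin\phi^\circ_1}{\sin\phi^\bullet_0\,\sin\phi^\bullet_1}.
\end{equation}
The origami map $\cQ$ is defined by $\cQ(v^\bullet)-\cQ(v^\circ)=|\cS(v^\bullet)-\cS(v^\circ)|$ along the sides of the tiles. We need the following special case of \cite[Theorem 1.2]{Mah23}.

\begin{theorem}[\cite{Mah23}]\label{thm:RSW}
There are absolute constants $L_*,p_*>0$ with the following property. Let $\rho\ge\delta>0$ and let $\cS$ be a proper s-embedding such that
\begin{itemize}
\item $|\cQ(v)-\cQ(v')|\le\frac12|\cS(v)-\cS(v')|$ whenever $|\cS(v)-\cS(v')|\ge\delta$;
\item all the inscribed circles have radius at least $\delta e^{-\rho/\delta}$.
\end{itemize}
Let $r\ge L_*\rho$, and discretize within $10\delta$ an annulus bounded by two concentric squares of sides $2r$ and $6r$. Under the FK--Ising measure with free boundary conditions, the annulus contains an open circuit around its hole with probability at least $p_*$. The same holds for the dual model.
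\end{theorem}

By comparison of boundary conditions \cite{Gri}, a dual-open circuit then has probability at least $p_*$ given any configuration outside the annulus.

\subsection{The s-embedding of a layered model}\label{sub:layered}
Let $V$ be the potential plus an arbitrary constant, and let $\widehat V_k:=V_k+2L_k$. Define $K_k^*$ by $e^{-2K_k^*}=\tanh K_k$, so that $\sinh 2K_k\sinh 2K_k^*=1$. Choose real numbers $x_j$, $j\in\frac12\Z$, with
\[
x_k-x_{k-1/2}=-\sinh 2V_k,\qquad x_{k+1/2}-x_k=\sinh 2\widehat V_k\qquad(k\in\Z).
\]
Set $\cS(j,t):=x_j+2it$, both for the spins $(j,t)\in\Z^2$ and for the dual vertices $(j,t)\in(\Z+\frac12)^2$.

\begin{lemma}\label{lem:emb}
Under \Bdd, the map $\cS$ is a proper s-embedding of the layered model. The sides of its tiles have lengths $\cosh2V_k$ and $\cosh2\widehat V_k$, and its inscribed radii are $\tanh2L_k$ and $\tanh2K_k^*$. The origami map depends only on the column, and its values $q_j$ satisfy
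\begin{equation}\label{eq:cone}
q_{k+1/2}-q_{k-1/2}=\tfrac12(e^{4L_k}-1)e^{2V_k}-\tfrac12(1-e^{-4L_k})e^{-2V_k}.
\end{equation}
\end{lemma}

\begin{proof}
Each tile is a translate of a kite with vertices $\pm i$, $-\sinh s_-$ and $\sinh s_+$. For a vertical edge, $(s_-,s_+)=(-2V_k,2\widehat V_k)$ and $s_-+s_+=4L_k$. For a horizontal edge, $(s_-,s_+)=(2\widehat V_k,-2V_{k+1})$ and $s_-+s_+=4K_k^*$.

In both cases $\sinh s_-+\sinh s_+\ge c$. The zigzag lines separating the columns of kites are graphs over the imaginary axis, and this inequality shows that they are ordered from left to right and go to infinity. So the kites tile the plane. A kite is tangential, and its inscribed radius is its area divided by its half-perimeter:
\[
\frac{\sinh s_-+\sinh s_+}{\cosh s_-+\cosh s_+}=\tanh\frac{s_-+s_+}2 .
\]
Let $\psi_\pm:=\arctan\sinh s_\pm$. The half-angles are $\frac12(\psi_-+\psi_+)$ at $\pm i$, and $\frac\pi2-\psi_\pm$ at the other two vertices. Since
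\[
\frac{\sin^2\frac12(\psi_-+\psi_+)}{\cos\psi_-\cos\psi_+}=\frac{\cosh(s_-+s_+)-1}{2}=\sinh^2\frac{s_-+s_+}2,
\]
formula \eqref{eq:weight} returns $L_k$ and $K_k$. Finally, $q_{k+1/2}-q_{k-1/2}=\cosh2\widehat V_k-\cosh2V_k$, which is \eqref{eq:cone}.
\end{proof}

Adding a constant to $V$ amounts to a Lorentz boost of the surface $(\cS,\cQ)\subset\R^{2,1}$. It changes the picture but not the model.

\subsection{A fermionic identity}
The next formula is a summed form of the linear relations for Kadanoff--Ceva fermions \cite{KC}. It holds for arbitrary positive couplings.

\begin{lemma}\label{lem:id}
For $I=[a,b]$, one has $\chi_I(a,b)=\exp(V_b-V_a+2L_b)$.
\end{lemma}

\begin{proof}
Work in $I\times[-T,T]$ with free boundary conditions, and let $u=(a,0)$. Define the disorder variables
\[
\mu_{k,t}:=\prod_{j=a}^k\exp(-2L_j\sigma_{j,t}\sigma_{j,t+1}),\qquad \mu_{a-1,t}:=1,\qquad\mu_{k,T}:=1,
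\]
and set
\[
P_k:=\sum_{t=0}^{T-1}\big\langle\sigma_u(\sigma_{k,t}-\sigma_{k,t+1})\mu_{k-1,t}\big\rangle .
\]
The difference of spins vanishes unless $\sigma_{k,t}\sigma_{k,t+1}=-1$. So replacing $\mu_{k-1,t}$ by $\mu_{k,t}$ multiplies $P_k$ by $e^{2L_k}$.

Fix $a\le k<b$ and put $\vartheta:=\tanh K_k$, $O_t:=\sigma_{k+1,t}-\vartheta\sigma_{k,t}$ and $f(t):=\langle\sigma_uO_t\mu_{k,t}\rangle$. For $\sigma,\sigma'\in\{\pm1\}$ one checks that
\[
(\sigma'+\vartheta\sigma)e^{-2K_k\sigma\sigma'}=\sigma'-\vartheta\sigma .
\]
Flipping the spins $(a,t),\dots,(k,t)$ therefore gives $\langle\sigma_uO_t\mu_{k,t-1}\rangle=f(t)$ for $1\le t\le T$. For $t=0$ the spin $\sigma_u$ is flipped too, and the result is $-f(0)$. The reflection $t\mapsto-t$ shows that it is also $f(0)$, so $f(0)=0$. Hence
\[
P_{k+1}-e^{\xi_k}P_k=\sum_{t=0}^{T-1}\big(f(t)-f(t+1)\big)=-f(T).
\]
As $T\to\infty$, we have $f(T)=\langle\sigma_uO_T\rangle\to0$ and $P_a=1-\langle\sigma_u\sigma_{a,T}\rangle\to1$. Thus $P_b\to e^{V_b-V_a}$. On the other hand, flipping all the spins above row $t$ gives
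\[
e^{2L_b}P_b=\sum_{t=0}^{T-1}\big(\langle\sigma_u\sigma_{b,t}\rangle+\langle\sigma_u\sigma_{b,t+1}\rangle\big),
\]
which tends to $\chi_I(a,b)$ by monotone convergence.
\end{proof}

\section{Construction of a welded periodic lattice}

\subsection{The vertical scale of a strip}

\begin{proposition}\label{prop:decay}
Under \Bdd, for every finite interval $I$, all $x,y\in I$ and all $t\in\Z$,
\[
G_I((x,0),(y,t))\le Ce^{-c|t|/\tau_I}.
\]
In particular, $\chi_I(x,y)\le C\tau_I$.
\end{proposition}

\begin{proof}
Write $I=[a,b]$ and $R=R_V(a,b)\le CN$.

\step{Step 1: Cutting and strengthening the strip.}
For $k\in I$, let $V'_k:=V_k-\min_{[a,k]}V\in[0,R]$. The increments of $V'$ satisfy $\xi_k\le\xi'_k\le\max(\xi_k,0)$. Hence $V'$ is the potential obtained by raising $L_k$ to $L_k+\frac12(\xi_k'-\xi_k)\le C$ for $a\le k<b$. We keep $L_b$ and all the $K_k$, $k\in I$, and set $V'_{b+1}:=V'_b+\xi_b$.

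\step{Step 2: Welding a piece of the square lattice.}
Attach on the right $N$ columns of a homogeneous lattice with increments $\xi=-V'_{b+1}/N$. This number is bounded, so the new couplings can be taken in $[c,C]$. Repeat the resulting block of $2N$ columns periodically. We obtain a layered model in the plane, with couplings in $[c,C]$, that dominates the original one on $I\times\Z$. Its potential, still denoted by $V'$, is periodic and has oscillation at most $R+C$. Embed this model by Lemma \ref{lem:emb}.

\step{Step 3: Choosing the boost.}
Add to $V'$ the constant for which the sum of \eqref{eq:cone} over a period vanishes. Then $\cQ$ is periodic, and
\[
e^{2\max V'}\le CNe^{-2\min V'},\qquad e^{-2\min V'}\le CNe^{2\max V'} .
\]
Together with the bound on the oscillation, this gives $e^{2|V'_k|}\le C\sqrt Ne^{R}$ for all $k$. We may thus choose $\delta=CN^{3/2}e^R$ such that the lengths $\cosh 2V'_k$ and $\cosh2\widehat V'_k$, summed over one period, add up to at most $\delta/4$. Then $\osc\cQ\le\delta/4$, and both the diameters of the tiles and the width of $\cS(I\times\Z)$ are at most $\delta$.

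The first assumption of Theorem \ref{thm:RSW} follows. The inscribed radii are bounded below by a constant $r_0\in(0,1)$, so the second one holds with
\[
\rho:=\delta\log(\delta/r_0)\le CN^{5/2}e^R\le C\tau_I .
\]

\step{Step 4: Returning to the original model.}
Let $t>0$ and $r:=\max(L_*,100)\rho$. Consider the annuli of Theorem \ref{thm:RSW} centered at $\cS(a,0)+10ijr$, for $1\le j\le t/(5r)-1$. They are disjoint. A path from row $0$ to row $t$ inside $I\times\Z$ visits the hole of each of them, so a dual-open circuit in any one of them blocks it.

By the Edwards--Sokal coupling and monotonicity, $G_I((x,0),(y,t))$ is at most the probability of such an open path for the free FK measure of the periodic model. This is at most $(1-p_*)^{t/(5r)-2}$.
\end{proof}

\subsection{Two estimates on correlations}
We now turn the vertical scale into bounds on correlations across the layers. In this subsection $I$ is a finite interval or $\Z$, and \Bdd\ is assumed.

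\begin{proposition}\label{prop:lower}
If $S=[a,b]\subset I$ has $N$ columns, then $G_I(a,b)\ge cN^{-4}e^{-\ell_V(a,b)}$.
\end{proposition}

\begin{proof}
Let $g(t):=G_S((a,0),(b,t))$. By Lemma \ref{lem:id}, (B) and Proposition \ref{prop:decay}, for every integer $T\ge0$,
\[
e^{V_b-V_a}\le\sum_tg(t)\le(2T+1)g(0)+C\tau_Se^{-cT/\tau_S}.
\]
Both $\tau_S$ and $e^{V_a-V_b}$ are at most $e^{CN}$. So for $T=\lceil C'N\tau_S\rceil$ with $C'$ large, the last term is at most half of the left-hand side. This gives $g(0)\ge ce^{V_b-V_a}/(N\tau_S)$, and $G_I(a,b)\ge g(0)$ by (A).
\end{proof}

\begin{proposition}\label{prop:exit}
Let $x\in S=[p,q]\subset I$. Then
\begin{equation}\label{eq:chi}
\chi_S(x,p)\le C\tau_S\,e^{\min_{[p,x]}V-V_p},\qquad \chi_S(x,q)\le C\tau_S\,e^{V_q-\max_{[x,q]}V}.
\end{equation}
Moreover, for all $y\in I$, with the convention $G_I(z,\cdot)=0$ for $z\notin I$,
\begin{equation}\label{eq:exit}
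G_I(x,y)\le\mathbf 1_{y\in S}G_S(x,y)+C\chi_S(x,p)G_I(p-1,y)+C\chi_S(x,q)G_I(q+1,y).
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:exit} follows from (C) and (B). Let $z$ be a point of $[x,q]$ where $V$ is maximal. If $z=q$, the second bound in \eqref{eq:chi} is Proposition \ref{prop:decay}. Otherwise, apply (C) inside $S$ to the sub-strip $[z+1,q]$, with $u=(q,t)$ and $v=(x,0)$. Summing over $t$ gives
\[
\chi_S(x,q)\le K_z\,\chi_{[z+1,q]}(z+1,q)\,\chi_S(z,x)\le Ce^{V_q-V_z}\tau_S,
\]
by Lemma \ref{lem:id} and Proposition \ref{prop:decay}. The first bound is proved in the same way with the sub-strip $[p,z-1]$, where $z$ now minimizes $V$ on $[p,x]$.
\end{proof}

\section{Proof of Theorem \ref{thm:det}}\label{sec:proof}

\subsection{Identification of the limit on a compact interval}\label{sub:ident}
Fix $U=[A,B]$. We treat two scenarios at once.
\begin{enumerate}
\item[(F)] We set $c_n(x,y):=-\lambda_n^{-1}\log G_{U_n}(\fl{nx},\fl{ny})$.
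\item[(P)] The interval $U$ is a climb, and $c_n(x,y):=-\lambda_n^{-1}\log G(\fl{nx},\fl{ny})$.
\end{enumerate}
We prove that in both of them $c_n\to d:=d_w^U$ uniformly on $U^2$. The index $w$ is dropped from $R$ and $\ell$.

\step{Step 1: Two inequalities for subsequential limits.}
Each $c_n$ is a pseudometric. Proposition \ref{prop:lower} and $\log n=o(\lambda_n)$ give $c_n\le\ell+o(1)$ uniformly. By the Arzel\`a--Ascoli argument, the sequence $(c_n)$ is precompact, and each subsequential limit $\mathsf c$ is a continuous pseudometric with $\mathsf c\le\ell$. Therefore
\[
\Delta:=d-\mathsf c\ge0,
\]
and we have to show that $\Delta=0$. Note that $|\Delta(x,y)-\Delta(x',y)|\le2d(x,x')$. In particular, the two ends of a climb are interchangeable in $\Delta$.

Let $p\le x\le q$ be in $U$ and let $y\in U\setminus(p,q)$. We claim that
\begin{equation}\label{eq:E}
\mathsf c(x,y)\ge\min\Big\{\mathsf c(p,y)+w_p-\min_{[p,x]}w,\ \ \mathsf c(q,y)+\max_{[x,q]}w-w_q\Big\}-R(p,q).
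\end{equation}
In scenario (F), the first entry of the minimum may be \emph{discarded} if $p=A\ne y$, and the second one if $q=B\neq y$.

The case $p=q$ is trivial, and by continuity we may otherwise assume $p<x<q$. Then \eqref{eq:E} is the limit of Proposition \ref{prop:exit} for $S=[\fl{np}+1,\fl{nq}-1]$, which does not contain $\fl{ny}$. To discard an entry, extend $S$ up to the corresponding end of $U_n$.

\step{Step 2: Skeletons.}
Consider points $A\le a_1\le b_1\le\dots\le a_k\le b_k\le B$ with $k\ge1$, and put $b_0:=A$, $a_{k+1}:=B$. We call the intervals $[b_i,a_{i+1}]$, $0\le i\le k$, the \emph{gaps}. Set
\[
H_i:=w_{b_i}-w_{a_i}\quad(1\le i\le k),\qquad D_i:=w_{b_i}-w_{a_{i+1}}\quad(1\le i<k).
\]
The points $a_i,b_i$, $1\le i\le k$, form a \emph{skeleton of level $h>0$} if:
\begin{enumerate}
\item[(S1)] for $1\le i\le k$, one has $w\ge w_{a_i}$ on $[b_{i-1},b_i]$ and $w\le w_{b_i}$ on $[a_i,a_{i+1}]$, so that $[a_i,b_i]$ is a climb;
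\item[(S2)] $R\le h$ on each gap;
\item[(S3)] if $k\ge2$, all the $H_i$ and $D_i$ are at least $h$.
\end{enumerate}
In scenario (P) we also require $a_1=A$ and $b_k=B$.

For each $\varepsilon>0$ there is a skeleton of level $\varepsilon$ such that
\begin{equation}\label{eq:fine}
w_s-w_t\le\varepsilon\quad\text{whenever }a_i\le s\le t\le b_i .
\end{equation}
To see this, maximize $\sum_{i}(H_i-\varepsilon)$ over $k\ge1$ and over the points, as in the definition of truncated variation \cite{Loc}. By uniform continuity only boundedly many terms can be non-negative, so a maximizer exists. Moving one point cannot increase the sum, which gives (S1). Inserting an interval in a gap gives (S2). Deleting an interval, or merging two consecutive ones, gives (S3). Splitting an interval gives \eqref{eq:fine}. In scenario (P), moving $a_1$ to $A$ and $b_k$ to $B$ does not decrease the sum.

\step{Step 3: Decimation.}
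We show by induction on $k$ that $\Delta$ vanishes on pairs of points of any skeleton. For $k=1$ this holds because $d(a_1,b_1)=0$. Let $k\ge2$, and let $H\ge h$ be the smallest of the numbers $H_i,D_i$.

\emph{Case 1: $H=D_i$ for some $i$.} Then $[a_i,b_{i+1}]$ is a climb, of height $H_i+H_{i+1}-D_i\ge H$. Removing $b_i$ and $a_{i+1}$ leaves a skeleton of level $H$. The removed points are at $d$-distance zero from $a_i$ and $b_{i+1}$, so the induction hypothesis concludes.

\emph{Case 2: $H=H_i$ for some $i$, and Case 1 does not occur.} In scenario (P) we have $H_1\ge D_1$ and $H_k\ge D_{k-1}$, so that $1<i<k$. Let $p:=b_{i-1}$ and $q:=a_{i+1}$. We have
\begin{equation}\label{eq:RH}
R(p,q)\le H .
\end{equation}
Indeed, two points $s\le t$ of $[p,q]$ either lie in the same gap, where (S2) applies, or satisfy $s\le b_i$ and $t\ge a_i$, where (S1) applies.

If $i<k$, then $D_i\ge H$ gives $w\ge w_q$ on $[p,q]$. If $i>1$, then $D_{i-1}\ge H$ gives $w\le w_p$ on $[p,q]$. If both hold, $w_p-w_q=D_{i-1}+D_i-H\ge H$. Thus removing $a_i$ and $b_i$ leaves a skeleton of level $H$.

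Assume $i<k$. The minimum of $w$ on $[a_i,b_{i+1}]$ is attained at $q$, so \eqref{eq:RH} gives $R(a_i,b_{i+1})=H_{i+1}$. Since $d(q,b_{i+1})=0$,
\[
d(a_i,q)\le\ell(a_i,b_{i+1})=H_{i+1}-(H-D_i+H_{i+1})=D_i-H .
\]
Symmetrically, if $i>1$, then $d(a_i,p)\le\ell(a_{i-1},b_i)=D_{i-1}-H$.

Let $y$ be a point of the new skeleton. By \eqref{eq:E} and \eqref{eq:RH},
\[
\mathsf c(a_i,y)\ge\min\{\mathsf c(p,y)+D_{i-1}-H,\ \mathsf c(q,y)+D_i-H\},
\]
where the first entry is discarded if $i=1$ and the second one if $i=k$. The triangle inequality for $d$ now yields
\begin{equation}\label{eq:max}
\Delta(a_i,y)\le\max\{\Delta(p,y),\Delta(q,y)\},
\end{equation}
with the same convention. The right-hand side is zero by induction. The same holds for $b_i$, and $\Delta(a_i,b_i)=0$. This completes the induction.

\step{Step 4: Arbitrary points.}
Take a skeleton $\Sigma$ of level $\varepsilon$ satisfying \eqref{eq:fine}. We claim that for all $x,y\in U$,
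\begin{equation}\label{eq:red}
\Delta(x,y)\le2\varepsilon+\max_{z\in\Sigma}\Delta(z,y).
\end{equation}
We may assume $x\ne y$. If $x\in[a_i,b_i]$, then $\ell(a_i,x)=\max_{[a_i,x]}w-w_x\le\varepsilon$, and \eqref{eq:red} follows.

Otherwise $x$ lies in a gap $[p,q]$. If $y\in(p,q)$, shorten the gap by moving to $y$ the endpoint which is on the same side of $x$ as $y$. Since $R(p,q)\le\varepsilon$, we have $d(p,x)\le w_p-w_x+\varepsilon$ and $d(x,q)\le w_x-w_q+\varepsilon$. Hence \eqref{eq:E} gives
\[
\Delta(x,y)\le2\varepsilon+\max\{\Delta(p,y),\Delta(q,y)\}.
\]
Each of $p,q$ is in $\Sigma$, or equals $y$, or is an end of $U$ whose entry can be discarded. This proves \eqref{eq:red}.

Applying \eqref{eq:red} in each variable and using Step 3 gives $\Delta\le4\varepsilon$. So $\Delta=0$. Scenario (F) is part (i) of the theorem.

\subsection{The infinite volume and conclusion of the proof}
Note that $d_w^U$ decreases to $d_w$ as $U$ increases to $\R$.

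Under assumption (a), scenario (P) applies to arbitrarily large climbs $U$. The limit of $c_n$ does not depend on $U$, so it equals $d_w$.

Under assumption (b), fix $M>0$, let $|x|,|y|\le M$ and take $U=[-r,r]$ with $r>M$. Proposition \ref{prop:exit}, with $S=U_n$ and $G\le1$, gives at the points $\fl{nx},\fl{ny}$
\[
0\le G-G_{U_n}\le\exp\big(\lambda_n\big[R_w(-r,r)+\max(w_x-w_{-r},w_r-w_x)+o(1)\big]\big).
\]
As $r\to\infty$ we have $R_w(-r,r)=o(r)$, while the maximum is $-\mu r+o(r)$. On the other hand, $G_{U_n}\ge\exp(-\lambda_n[2\osc_{[-M,M]}w+o(1)])$ by Proposition \ref{prop:lower}. So for every large $r$, the rescaled logarithm of $G$ converges to $d_w^U$ uniformly on $[-M,M]^2$. Again the limit does not depend on $r$, and it equals $d_w$. \qed

\section{Random couplings and the quantum chain}

In this section the constants may depend on the law of the couplings.

\subsection{The critical window}
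\begin{proof}[Proof of Theorem \ref{thm:main}]
Expand $\xi_k$ to first order in $\beta-\beta_c$. Donsker's theorem and the law of large numbers show that $n^{-1/2}V_{\fl{n\cdot}}$ converges in law to $W$. By Skorokhod's representation theorem we may couple the environments so that this convergence is almost sure. It remains to check (a) or (b) in Theorem \ref{thm:det}, with $\lambda_n=\sqrt n$.

If $\alpha<0$, then (b) holds. If $\alpha>0$, fix $r>0$. Let $A$ be the last point where $W=\inf_{[-r,\infty)}W-1$, and let $B$ be the first point where $W=\sup_{(-\infty,r]}W+1$. Then $[A,B]$ is a climb containing $[-r,r]$.

If $\alpha=0$, let $E_r$ be the event that a climb contains $[-r,r]$. It decreases with $r$, and by scaling its probability does not depend on $r$. The event $E_1$ occurs if $|W_x-x|<\frac12$ on $[-3,3]$: take the interval between the minimum and the maximum of $W$ on $[-3,3]$. So $\bigcap_rE_r$ has positive probability. It is invariant under Brownian scaling, which is ergodic, so it is almost sure.

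We turn to the last assertions. Being the limit of the $c_n$, the function $d_W$ satisfies \eqref{eq:E}. Hence, for $0<r<1$,
\[
d_W(0,1)\ge\min(W_{-r},-W_r)-R_W(-r,r).
\]
For $\alpha=0$, the right-hand side is positive with a probability that is positive and independent of $r$. By Blumenthal's law this happens almost surely for some $r$. The same is true for all $\alpha$, by absolute continuity on $[-1,1]$. Finally, $d_W(0,1)\le2\osc_{[0,1]}W$ is arbitrarily small with positive probability, so it is not constant.
\end{proof}

\subsection{Activated scaling}
\begin{proof}[Proof of Theorem \ref{thm:time}]
We keep the coupling above and argue for a fixed realization. Write $d=d_W$ and $\lambda_n=\sqrt n$. Call a sequence of integers $(t_n)$ \emph{admissible} if $\lambda_n^{-1}\log t_n\to\gamma$, and denote by $c_n^{(t)}(x,y)$ the left-hand side in the theorem.

\step{Step 1: Upper bound.}
Let $[a,b]$ be a climb of height $H>\gamma$. Let $S=[\fl{na},\fl{nb}]$ and define $g$ as in the proof of Proposition \ref{prop:lower}. Both $\sum_tg(t)$ and $\tau_S$ are $e^{(H+o(1))\lambda_n}$. By (B), with $T$ as in that proof,
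\[
\tfrac12\sum_tg(t)\le2t_n+1+2Tg(t_n).
\]
Hence $g(t_n)\ge e^{-o(\lambda_n)}$. By (A), $\limsup c_n^{(t)}(x,y)\le d(x,a)+d(a,y)$.

Almost surely, no two local extrema of $W$ differ by exactly $\gamma$. A climb of height $\gamma$ can therefore be extended at one of its ends to a higher climb, and all the endpoints involved are at $d$-distance zero. Thus $\limsup c_n^{(t)}\le d_W^{[\gamma]}<\infty$.

\step{Step 2: Lower bound.}
Let $\mathsf e(x,y)$ be the infimum of $\liminf c_n^{(t)}(x,y)$ over all admissible sequences. By (A) and (B), the function $\mathsf e$ is $1$-Lipschitz for $d$ in each variable, and $\mathsf e\ge d$.

If $R_W(p,q)<\gamma$, then \eqref{eq:E} holds for $\mathsf e$ and for \emph{every} $y$. To see this, apply (C) with $u=(\fl{nx},0)$ and $v=(\fl{ny},t_n)$. By Proposition \ref{prop:decay}, the first term and the terms with $|t|>t_n/2$ sum to at most $\exp(-e^{\eta\lambda_n})$ for some $\eta>0$. In the other terms, bound the second factor by its value at vertical distance $\lceil t_n/2\rceil$, using (B). Then use \eqref{eq:chi} and the fact that $(\lceil t_n/2\rceil)$ is admissible.

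Now set $\Delta:=d_W^{[\gamma]}-\mathsf e$. The function $d_W^{[\gamma]}$ is also $1$-Lipschitz for $d$ in each variable. Choose a climb $U$ of height at least $\gamma$ containing $x$ and $y$, and in it a skeleton of level $\varepsilon<\gamma$ satisfying \eqref{eq:fine}. Decimate this skeleton as in Section \ref{sub:ident}, scenario (P), and stop as soon as all its climbs have height at least $\gamma$.

Each step has $H<\gamma$. So \eqref{eq:max} and \eqref{eq:red} hold for the new $\Delta$ and for all $y$, with the same proofs and without shortening any gap. Using them in each variable, we get $\Delta(x,y)\le4\varepsilon+\max\Delta(z,z')$, where $z,z'$ range over the final skeleton. Such a point $z$ is an end of a climb of height at least $\gamma$, so $d_W^{[\gamma]}(z,z')\le d(z,z')\le\mathsf e(z,z')$. Hence $\Delta\le4\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{The two correlation lengths}
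\begin{proof}[Proof of Theorem \ref{thm:lengths}]
Write $m=m(\beta)<0$. Almost surely, Theorem \ref{thm:det} applies with $\lambda_n=n$ and $w_x=mx$. Then $\ell_w(x,y)=|m||x-y|$ is already a metric, which gives the first limit.

Let $M(s):=\E[e^{s\xi_0}]$ and let $s$ minimize $M$ on $[0,p]$. Then $s>0$ and $M(s)<1$. The number $v:=M'(s)/M(s)$ satisfies $v\le0$ and $(p-s)v=0$.

\step{Step 1: Lower bound.}
Tilt the law of the columns $0,\dots,n-1$ by $e^{sV_n}M(s)^{-n}$. Under the tilted law, the event that $|V_k-vk|\le\varepsilon n$ for all $0\le k\le n$ has probability tending to $1$. Its original probability is therefore at least $\frac12M(s)^ne^{-s(v+\varepsilon)n}$ for large $n$. On this event $\ell_V(0,n)\le(3\varepsilon-v)n$. Proposition \ref{prop:lower} gives
\[
\E[G(0,n)^p]\ge M(s)^n\exp\big((p-s)vn-4p\varepsilon n-o(n)\big),
\]
and we let $\varepsilon\to0$.

\step{Step 2: Upper bound.}
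Fix an integer $r\ge2$, and let $U=[-r,r]$ and $S=[-rn,rn]$. For a continuous function $w$, put $f(x):=\min_{[-r,x]}w$. If $x\le y$, then
\[
0\le f(x)-f(y)\le w_x-\min_{[x,y]}w\le\ell_w(x,y).
\]
Summing along chains gives $d_w^U(0,1)\ge(\min_{[-r,0]}w-w_1)^+$. Consequently, uniformly over all environments,
\begin{equation}\label{eq:unif}
G_S(0,n)\le e^{-F+o(n)},\qquad F:=\big(\min_{[-rn,0]}V-V_n\big)^+ .
\end{equation}
Indeed, the increments of $V$ are bounded. A sequence of counterexamples would have a subsequence along which $n^{-1}V_{\fl{n\cdot}}$ converges, contradicting Theorem \ref{thm:det}(i). Moreover,
\[
\E[e^{-pF}]\le\E[e^{-sF}]\le\sum_{a=-rn}^0\E[e^{s(V_n-V_a)}]\le(rn+1)M(s)^n .
\]

It remains to compare $G$ with $G_S$. By Hoeffding's maximal inequality, outside an event of probability $4e^{-crn}$ we have $|V_k-mk|\le|m|rn/8$ on $S$. Here $c$ may depend on $\beta$ but not on $r$. In that case $R_V(-rn,rn)\le|m|rn/4$, and Proposition \ref{prop:exit} gives
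\[
G(0,n)\le G_S(0,n)+C(rn)^3e^{-|m|rn/2}.
\]
For $r$ large, both errors contribute $o(M(s)^n)$ to $\E[G(0,n)^p]$. With \eqref{eq:unif}, this proves the second limit.

Finally, $\log M(s)=ms+\frac12\operatorname{Var}(\xi_0)s^2+O(s^3)$ uniformly near $\beta_c$. By convexity, the minimum of $\log M$ on $[0,p]$ is equivalent to $-m^2/(2\varsigma^2)$ as $\beta\uparrow\beta_c$.
\end{proof}

\subsection{The transverse-field Ising chain}\label{sub:quantum}
Let $X_k,Z_k$ be Pauli matrices. For $I=[a,b]$ and $J_k,h_k\in[\Lambda^{-1},\Lambda]$, consider
\[
\mathcal H_I=-\sum_{k=a}^{b-1}J_kZ_kZ_{k+1}-\sum_{k=a}^bh_kX_k,
\]
with ground state $\Omega$ and ground state energy $E_0$. For $t\in\R$, set
\[
G_I((x,0),(y,t)):=\big\langle\Omega,Z_xe^{-|t|(\mathcal H_I-E_0)}Z_y\Omega\big\rangle,
\]
and let $G$ be the increasing limit of $G_I$ as $I\uparrow\Z$. The potential now has increments $\xi_k:=\log(J_k/h_k)$. In the random case, the pairs $(J_k,h_k)$ are i.i.d.\ with $\operatorname{Var}\log(J_0/h_0)>0$, and the parameter $\beta$ multiplies all the $J_k$.

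\begin{theorem}
With this notation, Theorems \ref{thm:main}, \ref{thm:lengths} and \ref{thm:det} hold for the transverse-field Ising chain.
\end{theorem}

\begin{proof}
The proofs of these theorems use the model only through (A) and Propositions \ref{prop:lower} and \ref{prop:exit}. These propositions follow in turn from (A), (B), (C), Lemma \ref{lem:id} and Proposition \ref{prop:decay}. We check these inputs for finite $I$, with integrals over $t$ in place of sums. The resulting bounds are uniform in $I$ and pass to $G$.

Consider the layered model with $K_k=\varepsilon J_k$ and $e^{-2L_k}=\varepsilon h_k$. Its symmetrized transfer matrix is proportional to $1-\varepsilon\mathcal H_I+O(\varepsilon^2)$. As $\varepsilon\to0$, its correlations at vertical distance $\fl{t/\varepsilon}$ converge to the quantum ones, with an exponential bound in $t$ that is uniform in $\varepsilon$. Its potential converges as well. Hence (A), (B) and (C) pass to the limit, with $K_k\sum_t$ replaced by $J_k\int dt$. Lemma \ref{lem:id} becomes
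\[
\chi_I(a,b):=\int_\R G_I((a,0),(b,t))\,dt=h_b^{-1}e^{V_b-V_a}.
\]

The constants of Proposition \ref{prop:decay} are not uniform in $\varepsilon$, so we check it directly. The spectral gap of $\mathcal H_I$ is twice the smallest singular value of the upper bidiagonal matrix $\mathsf D$ with $\mathsf D_{kk}=h_k$ and $\mathsf D_{k,k+1}=J_k$; see \cite{LSM,Pfe}. The inverse of $\mathsf D$ is upper triangular, with $|(\mathsf D^{-1})_{jk}|=h_k^{-1}e^{V_k-V_j}$ for $j\le k$. So the gap is at least $cN^{-1}e^{-R_V(a,b)}\ge c/\tau_I$. The vectors $Z_x\Omega$ have norm one and are orthogonal to $\Omega$ by spin-flip symmetry. Therefore $G_I((x,0),(y,t))\le e^{-c|t|/\tau_I}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Chl} D. Cheliotis, \emph{Diffusion in random environment and the renewal theorem}, Ann. Probab. 33 (2005).
\bibitem{Che20} D. Chelkak, \emph{Ising model and s-embeddings of planar graphs}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
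\bibitem{CHM} D. Chelkak, C. Hongler, R. Mahfouf, \emph{Magnetization in the zig-zag layered Ising model and orthogonal polynomials}, Ann. Inst. Fourier 74 (2024).
\bibitem{CW} D. Chelkak, Y. Wei, \emph{Strong RSW estimates for the FK-Ising model on s-embeddings}, arXiv:2610.11990.
\bibitem{CGH} O. Collin, G. Giacomin, Y. Hu, \emph{Infinite disorder renormalization fixed point for the continuum random field Ising chain}, Probab. Theory Related Fields 190 (2024).
\bibitem{CGG} F. Comets, G. Giacomin, R. L. Greenblatt, \emph{Continuum limit of random matrix products in statistical mechanics of disordered systems}, Comm. Math. Phys. 369 (2019).
\bibitem{F92} D. S. Fisher, \emph{Random transverse field Ising spin chains}, Phys. Rev. Lett. 69 (1992).
\bibitem{F95} D. S. Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B 51 (1995).
\bibitem{FY} D. S. Fisher, A. P. Young, \emph{Distributions of gaps and end-to-end correlations in random transverse-field Ising spin chains}, Phys. Rev. B 58 (1998).
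\bibitem{Gri} G. Grimmett, \emph{The random-cluster model}, Springer, 2006.
\bibitem{IM} F. Igl\'oi, C. Monthus, \emph{Strong disorder RG approach of random systems}, Phys. Rep. 412 (2005).
\bibitem{KC} L. P. Kadanoff, H. Ceva, \emph{Determination of an operator algebra for the two-dimensional Ising model}, Phys. Rev. B 3 (1971).
\bibitem{Lieb} E. H. Lieb, \emph{A refinement of Simon's correlation inequality}, Comm. Math. Phys. 77 (1980).
\bibitem{LSM} E. Lieb, T. Schultz, D. Mattis, \emph{Two soluble models of an antiferromagnetic chain}, Ann. Physics 16 (1961).
\bibitem{Loc} R. \L ochowski, \emph{On truncated variation of Brownian motion with drift}, Bull. Pol. Acad. Sci. Math. 56 (2008).
\bibitem{MDH} S.-K. Ma, C. Dasgupta, C.-K. Hu, \emph{Random antiferromagnetic chain}, Phys. Rev. Lett. 43 (1979).
\bibitem{Mah23} R. Mahfouf, \emph{Crossing estimates for the Ising model on general s-embeddings}, arXiv:2309.08470.
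\bibitem{Mah25} R. Mahfouf, \emph{The near critical random bond Ising model via embedding deformation}, arXiv:2509.08928.
\bibitem{McC} B. M. McCoy, \emph{Theory of a two-dimensional Ising model with random impurities. III. Boundary effects}, Phys. Rev. 188 (1969).
\bibitem{MW} B. M. McCoy, T. T. Wu, \emph{Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics}, Phys. Rev. 176 (1968).
\bibitem{MMS} A. Messager, S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977).
\bibitem{NP} J. Neveu, J. Pitman, \emph{Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion}, S\'eminaire de Probabilit\'es XXIII, Springer, 1989.
\bibitem{New} C. M. Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete 33 (1975).
\bibitem{Pfe} P. Pfeuty, \emph{An exact result for the 1D random Ising model in a transverse field}, Phys. Lett. A 72 (1979).
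\bibitem{SM} R. Shankar, G. Murthy, \emph{Nearest-neighbor frustrated random-bond model in $d=2$: some exact results}, Phys. Rev. B 36 (1987).
\bibitem{YR} A. P. Young, H. Rieger, \emph{Numerical study of the random transverse-field Ising spin chain}, Phys. Rev. B 53 (1996).
\end{thebibliography}

\end{document}
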